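\documentclass{amsart}
\usepackage{amsfonts}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{define}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\Sk}{{\rm Sk}}
\newcommand{\vol}{{\rm vol}\,}

\begin{document}

\title[Existence of tame integrable systems]{Every Closed Symplectic Manifold
Carries a Tame Integrable Hamiltonian System}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We show that every closed symplectic manifold, of any dimension and with any
cohomology class, carries a smooth completely integrable Hamiltonian system whose
fibers are finite unions of isotropic submanifolds and whose base space is a
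compact stratified manifold. The singularities are nondegenerate outside
codimension two in the base. In dimension four, only one fiber can be degenerate.
\end{abstract}
\maketitle

\section{Introduction}

This paper deals with the existence problem for integrable Hamiltonian systems. The
topological theory of these systems regards them as Lagrangian torus fibrations with
singular fibers. After the work of Duistermaat \cite{Du} on the regular part, and of
Fomenko's school \cite{BF} on singularities of corank one, Zung \cite{Z1,Z2} gave a
classification of systems whose base space is stratified, and proposed to use such
fibrations for constructing symplectic manifolds. One would like to know which closed
symplectic manifolds can be described in this way. Let us review what is known.

If nothing is asked of the singularities, then all of them can (see \cite{Fo}). One
fills the manifold, up to measure zero, with countably many disjoint Darboux balls,
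and puts on each ball a system which is flat along its boundary. This says nothing
about the manifold: the base space has infinitely many pieces, and all the topology is
hidden in one wild level set. At the other extreme, very few manifolds carry toric or
almost toric systems \cite{De,LS}.

Between these extremes there are constructions from algebraic geometry. Ruan
\cite{Ru} and Harada and Kaveh \cite{HK} use degenerations of projective varieties,
and Kaveh \cite{Ka} finds a dense toric open set in every smooth projective variety.
Evans and Mauri \cite{EM} fiber certain affine varieties by coning off a fibration of
the boundary along the Liouville flow. These fibrations are in general only continuous
along the singular fibers.

If the class $[\omega]$ is rational, then by Donaldson \cite{Do}, Biran \cite{Bi} and
Giroux \cite{Gi} the manifold is the union of a disk bundle over a symplectic
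hypersurface and an isotropic skeleton. By iterating this decomposition one can get a
Lagrangian fibration over a simplex, a fact which is presumably known to experts. For
a generic class there is no such hypersurface. Opshtein \cite{Op2} replaced it, in
dimension four, by a union of curves with real weights. To our knowledge, no
existence theorem with isotropic fibers was known for general symplectic forms, even
in dimension four.

We now state our results. A {\it moment map} on $(M^{2n},\omega)$ is a smooth map
${\bf F}:M\to\R^n$ whose components Poisson commute and are independent almost
everywhere. The {\it fibers} of the system are the connected components of the level
sets of $\bf F$, and $\pi:M\to O$ denotes the projection to the space of fibers.

\begin{define}\label{def:tame}
An integrable system $\pi:M\to O$ on a closed symplectic manifold is {\it tame} if it
has the following properties.

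(T1) Every fiber is a finite union of isotropic submanifolds.

(T2) $O$ is an $n$-dimensional stratified manifold with finitely many strata, and the
fibers over the $n$-dimensional strata are Liouville tori.

(T3) Every point of a $k$-dimensional stratum has a neighborhood $B^k\times C$, where
$B^k$ is a ball and $C$ is a cone over a compact stratified manifold, over which $\pi$
is homeomorphic to the product of the identity of $B^k$ with $\pi^{-1}(C)\to C$.
\end{define}

Conditions (T2) and (T3) are Hypothesis (H2) of \cite{Z2}, except that we do not ask
the stratification to be the coarsest possible one. Condition (T1) is a weak form of
Hypothesis (H1) of that paper.

\begin{thm}\label{thm:main}
Every closed symplectic manifold admits a tame integrable system, given by a global
smooth moment map.
\end{thm}

We also control the singularities. As in \cite{Z2}, a singular point is called
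nondegenerate if it is nondegenerate for some moment map which defines the system near
its fiber.

\begin{thm}\label{thm:sing}
The system of Theorem \ref{thm:main} can be chosen together with a closed union
$\Sigma\subset O$ of strata of codimension at least two, in such a way that:

a) All singular points outside $\pi^{-1}(\Sigma)$ are nondegenerate. They have no
focus-focus component and at most one hyperbolic component.

b) Every fiber over $\Sigma$ is a bundle, with a closed manifold as fiber, over the
skeleton of a Weinstein manifold.

c) If $M$ is connected and $n=2$, then $\Sigma$ is a single point.
\end{thm}

The main ingredient is a version of the Donaldson--Giroux decomposition for arbitrary
symplectic forms. We find a normal crossing divisor which carries $[\omega]$ with
positive real weights, and all of whose open strata are of Weinstein type. The system
is then built stratum by stratum, starting from the points. The construction has two
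consequences which do not mention integrable systems.

\begin{thm}\label{thm:appl}
Let $(M,\omega)$ be a closed symplectic manifold.

a) $M$ contains a compact connected set which is a finite union of isotropic
submanifolds and which cannot be displaced by a Hamiltonian diffeomorphism.

b) There are finitely many ellipsoids $E_1,\dots,E_p$, of total volume $\vol M$, such
that for every $t<1$ the disjoint union of the $tE_i$ embeds symplectically in $M$.
\end{thm}

Part b) is due to Opshtein in dimension four \cite{Op2}, and follows from his work
\cite{Op1} for rational classes.

Several ideas used below are borrowed. The use of several line bundles with real
weights is Opshtein's, the convexity of $-\log|s|$ goes back to \cite{Do}, and coning
along the Liouville flow is taken from \cite{EM}. Commuting circle actions near a
normal crossing divisor were constructed in \cite{Mc,TMZ} and used in \cite{BSV}. We
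construct them again, because we need to do it among forms which tame one fixed almost
complex structure.

Let us also say what is not proved. Our moment maps are flat along the skeleta, and we
do not claim that the fibers over $\Sigma$ are finite unions of orbits, as (H1) would
require. The existence of real-analytic systems is not settled here.

The paper is organized as follows. Section \ref{sec:div} constructs the divisor.
Section \ref{sec:sing} describes the singularities that we use, and shows that a
fibration with only these singularities is a tame integrable system. Section
\ref{sec:ex} contains the construction of the fibration, the applications and two
examples.

\section{Divisors with Weinstein strata}\label{sec:div}

We assume that $M$ is connected. Circles have period 1, and $d^c\phi=d\phi\circ J$.
Given hypersurfaces $D_1,\dots,D_r$ and a set of indices $I$, we put
$$D_I=\bigcap_{j\in I}D_j,\qquad D_I^\circ=D_I\setminus\bigcup_{j\notin I}D_j,
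\qquad D_\emptyset=M.$$

A {\it Liouville domain} is a compact symplectic manifold with a primitive $\lambda$
of the symplectic form whose Liouville field $X$, given by $i_Xd\lambda=\lambda$,
points outwards along the boundary. We denote the flow of $X$ by $g_X^t$. The {\it
skeleton} is the set of points whose forward trajectory does not reach the boundary.
The domain is {\it Weinstein} if $X$ is gradient-like for a Morse function which has
the boundary as its regular maximal level. In that case the skeleton is the union of
the stable manifolds of the finitely many zeros of $X$, and these are isotropic cells
\cite[Chapter 11]{CE}.

\subsection{Line bundles and sections}

Fix an almost complex structure $J_0$ compatible with $\omega$, with metric $g$. Let
$E_\kappa$, $\kappa\to\infty$, be direct sums of a fixed number of Hermitian line
bundles with connection, whose curvatures are $-2\pi i(\kappa\omega+O(1))$, the error
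being bounded in each $C^p$ norm of $g$. We measure sections in the metric $\kappa g$.
Sections $s$ of $E_\kappa$ are {\it asymptotically holomorphic} if, for each $p$,
$$|\nabla^ps|=O(1),\qquad |\nabla^p\bar\partial s|=O(\kappa^{-1/2}).$$
They are {\it $\eta$-transverse} if $\nabla s$ has a right inverse of norm at most
$1/\eta$ wherever $|s|\le\eta$.

We use Auroux's version of Donaldson's theorem \cite[Theorem 1.1]{Au}, applied to the
zero section. It says that, given asymptotically holomorphic sections of $E_\kappa$
and $\delta>0$, there are $\eta>0$ and, for all large $\kappa$, asymptotically
holomorphic $\eta$-transverse sections at $C^1$ distance less than $\delta$ from the
given ones. The class $[\omega]$ need not be rational.

For a section $s_j$ of a Hermitian line bundle with connection, we write
$$D_j=s_j^{-1}(0),\qquad \vartheta_j=\frac1{2\pi}\,{\rm Im}\,\frac{\nabla s_j}{s_j}.$$
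If the curvature is $-2\pi i\,c_j$, then $d\vartheta_j=-c_j$ outside $D_j$.

\begin{prop}\label{prop:div}
There exist an almost complex structure $J$ tamed by $\omega$, and sections
$s_1,\dots,s_r$ of Hermitian line bundles $L_1,\dots,L_r$ with connection, such that:

a) For each $I$, the section $s_I=(s_j)_{j\in I}$ vanishes transversally. Each $\nabla
s_j$ is $J$-linear near $D_j$. In particular the $D_I$ are $J$-holomorphic.

b) Each of the bundles occurs $n+1$ times in the list.

c) For each $I$ with $|I|\le n$ there are numbers $v_j>0$, $j\notin I$, and a smooth
1-form $\gamma_I$ on $M$ with the following properties. We have $\omega=\sum_{j\notin
I}v_jc_j$, the form $\omega+d\gamma_I$ tames $J$, and the function
$\phi_I=-\frac1{2\pi}\sum_{j\notin I}v_j\log|s_j|$ satisfies
$$-d^c\phi_I=-\sum_{j\notin I}v_j\vartheta_j+\gamma_I.$$
\end{prop}

{\it Proof}. Choose a linear map $\sigma$ which assigns to each class in $H^2(M,\R)$ a
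closed form representing it, with $\sigma([\omega])=\omega$. Let $e_1,\dots,e_b$ be a
basis of the lattice of integral classes. Write $\kappa[\omega]=\ell+\sum t_ie_i$,
with $\ell$ integral and $|t_i|\le1/2$. Then
\begin{equation}\label{eq:convex}
\kappa[\omega]=\sum_{i=1}^b\sum_{\pm}\frac{1\pm t_i}{2b}\,(\ell\pm be_i).
\end{equation}
For each of these $2b$ classes take a line bundle with curvature $-2\pi
i\,\sigma(\ell\pm be_i)$, and repeat it $n+1$ times. This is our list. All the
curvatures are of the form $-2\pi i(\kappa\omega+O(1))$. If $|I|\le n$, then each
class still occurs outside $I$. Sharing its coefficient in (\ref{eq:convex}) among
these occurrences, we get numbers $v_j$ with $0<\kappa v_j\le1$ and $\sum_{j\notin
I}v_jc_j=\omega$.

Apply Auroux's theorem to $\bigoplus_{j\in I}L_j$ for all $I$ in turn. At each step
take the perturbation so small that it loses at most half of the transversality
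already obtained. We get asymptotically holomorphic sections for which every $s_I$ is
$\eta$-transverse, with $\eta$ independent of $\kappa$.

We now correct $J_0$. Put $\eta'=\eta/(2\sqrt r)$, and let $\chi$ be a cut-off function
equal to 1 on $[0,\eta']$ and to 0 on $[2\eta',\infty)$. The functions
$$\chi_I=\prod_{j\in I}\chi(|s_j|)\prod_{j\notin I}(1-\chi(|s_j|))$$
form a partition of unity. On the support of $\chi_I$ we have $|s_I|\le\eta$, so the
forms $\partial s_j$, $j\in I$, are uniformly independent there when $\kappa$ is
large. Let $\mu_I$ be the linear map from $(1,0)$-forms to $(0,1)$-forms which sends
$\partial s_j$ to $\bar\partial s_j$ for $j\in I$ and vanishes on the orthogonal
complement of these forms. Put $\mu=\sum\chi_I\mu_I$. Then $\mu=O(\kappa^{-1/2})$ in
$C^1$, and $\mu(\partial s_j)=\bar\partial s_j$ wherever $|s_j|\le\eta'$.

Define $J$ by declaring its $(1,0)$-forms to be the forms $\xi+\mu(\xi)$. It is tamed
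by $\omega$ for large $\kappa$. The form $\bar\partial_Js_j$ vanishes on
$\{|s_j|\le\eta'\}$, which proves a), and it is $O(\kappa^{-1/2})$ in $C^1$
everywhere. The identity in c) holds with
$$\gamma_I=\frac1\pi\sum_{j\notin I}v_j\,{\rm Im}\,\frac{\bar\partial_Js_j}{s_j}.$$
This form is smooth on $M$, and $\kappa\,d\gamma_I=O(\kappa^{-1/2})$ in the metric
$\kappa g$, in which $\kappa\omega$ has unit size. Hence $\omega+d\gamma_I$ tames $J$
for large $\kappa$. $\blacksquare$

From now on these data are fixed, and $\kappa$ plays no further role.

\subsection{Local ${\mathbb S}^1$-actions}

\begin{prop}\label{prop:circle}
There are a symplectic form $\omega'=\omega+d\beta$ taming $J$ and, for each $j$, an
$\omega'$-Hamiltonian circle action near $D_j$ which is the positive rotation of a
tubular neighborhood. Each action preserves all the $D_l$, and the actions commute
near the intersections of the hypersurfaces.
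\end{prop}

{\it Proof}. We construct the actions one at a time. Suppose that those with index
$l<j$ are given. Call an object {\it invariant} if, for each $l<j$, it is invariant
under the $l$-th action on some neighborhood of $D_l$. We assume inductively that we
have an invariant form $\omega_{j-1}$ which tames $J$ and is cohomologous to $\omega$.
We also assume that the radius function $r_l$ of the $l$-th tubular neighborhood is
preserved by the actions of index at most $l$, each near its own hypersurface.

An object $T$ which varies in a convex set preserved by the actions can be made
invariant. For $l=1,\dots,j-1$ in turn, replace it by $\chi(r_l){\rm
Av}_lT+(1-\chi(r_l))T$, where ${\rm Av}_l$ is the average over the $l$-th action and
$\chi$ is a cut-off function with small support. Since the actions commute, each step
keeps the invariance obtained before. We apply this to three objects:

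1) an affine connection on $M$ for which all the $D_l$ are totally geodesic;

2) a Euclidean metric on the normal bundle $\nu_j$ of $D_j$;

3) a splitting $\iota:\nu_j\to TM|_{D_j}$ whose image is tangent to $D_l$ along
$D_j\cap D_l$, for every $l\neq j$.

These exist by partitions of unity. By Proposition \ref{prop:div} a), we may start with
a Hermitian metric and a $J$-linear splitting. At a point of $D_j\cap D_l$ the $l$-th
action is the identity on $TD_l$, so it fixes the metric and the splitting there.
Therefore, if the cut-off functions have small supports, the averaged metric and
splitting are as $C^0$-close as we wish to the initial ones.

The map $\exp\circ\,\iota$ is an equivariant tubular neighborhood of $D_j$, which sends
$\nu_j|_{D_j\cap D_l}$ into $D_l$. We define the $j$-th action $\tau^t$ to be its
rotation, with generator $R_j$ and radius function $r_j$. It preserves the $D_l$ and
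commutes with the previous actions. Along $D_j$ its differential is as close as we wish
to being $J$-linear. So we may assume that ${\rm Av}_j\,\omega_{j-1}$ tames $J$ along
$D_j$, and hence near $D_j$. We have
$${\rm Av}_j\,\omega_{j-1}-\omega_{j-1}=d\beta_j,\qquad
\beta_j=\int_0^1\!\!\int_0^t(\tau^u)^*\,i_{R_j}\omega_{j-1}\,du\,dt,$$
where $\beta_j$ is invariant and $|\beta_j|=O(r_j)$. Put
$$\omega_j=\omega_{j-1}+d(\chi(r_j)\beta_j)=(1-\chi)\,\omega_{j-1}+\chi\,{\rm
Av}_j\,\omega_{j-1}+\chi'\,dr_j\wedge\beta_j.$$
Here $\chi$ equals 1 near 0, has small support, and $|t\chi'(t)|$ is uniformly small,
which is possible for a function of $\log t$. Then $\omega_j$ tames $J$, is invariant,
and is preserved by the $j$-th action near $D_j$. Take $\omega'=\omega_r$. The closed
form $i_{R_j}\omega'$ vanishes along $D_j$, so it is exact nearby. $\blacksquare$

We write $i_{R_j}\omega'=-d\rho_j$, with $\rho_j=0$ on $D_j$. Then $\rho_j>0$ off
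$D_j$, and the $\rho_j$ Poisson commute near the intersections. Near a point of $D_I$
there are Darboux coordinates $(z,y)\in\C^I\times\R^{2n-2|I|}$ in which
$\rho_j=\pi|z_j|^2$ for $j\in I$. We denote by $\T^I$ the torus which they generate.
Since $\omega$ and $\omega'$ are cohomologous and tame the same $J$, they are
isomorphic by Moser's theorem.

\subsection{Liouville forms on the strata}

Let $S$ be a connected component of $D_I$ of positive dimension, and put
$S^\circ=S\cap D_I^\circ$. The form
\begin{equation}\label{eq:lambda}
\lambda=-\sum_{j\notin I}v_j\vartheta_j+\beta
\end{equation}
is a primitive of $\omega'$ on $S^\circ$. For small $\epsilon>0$, choose a smooth
function $f$ on $(0,\infty)$ which tends to $+\infty$ at 0, has $f'<0$ on
$(0,\epsilon)$, and vanishes on $[\epsilon,\infty)$. Put
\begin{equation}\label{eq:psi}
\psi=\sum_{j\notin I}f(\rho_j),
\end{equation}
each term being extended by zero. This function is proper on $S^\circ$.

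\begin{prop}\label{prop:wein}
If $\epsilon$ is small enough, then:

a) $\lambda(R_j)<0$ on $S^\circ\cap\{\rho_j\le\epsilon\}$, for every $j\notin I$.

b) There is a primitive $\lambda'$ of $\omega'$ on $S^\circ$ whose Liouville field $X$
satisfies $X\psi>0$ on $\{\psi\ge1\}$, and for which the completion of $\{\psi\le1\}$
is a Weinstein manifold. Its skeleton is connected and is a finite union of isotropic
cells.

c) The normal bundles $\nu_j$, $j\in I$, are trivial on $S^\circ$.
\end{prop}

{\it Proof}. For $l\ne j$, the section $\nabla_{R_j}s_l$ vanishes on $D_j$ and on
$D_l$, so it is $O(|s_j||s_l|)$. Hence $\vartheta_l(R_j)$ tends to 0 uniformly as we
approach $D_j$, and so does $\beta(R_j)$. On the other hand $\vartheta_j(R_j)$ stays
above a positive constant, because $R_j$ rotates the normal planes positively. This
proves a). The derivative of $\rho_j$ along the Liouville field of $\lambda$ is
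$\lambda(R_j)$. Therefore $\psi$ increases strictly along this field wherever
$\psi>0$.

For b), put $\phi=\phi_I|_S$ and
$$\lambda_u=-d^c\phi+u(\beta-\gamma_I),\qquad 0\le u\le1.$$
Then $\lambda_1=\lambda$, and $d\lambda_u=(1-u)(\omega+d\gamma_I)+u\omega'$ is a smooth
form taming $J$ on the compact manifold $S$. Define $Y_u$ by
$i_{Y_u}d\lambda_u=-d^c\phi$. The norms $|Y_u|$ and $|d\phi|$ are comparable, and
\begin{equation}\label{eq:grad}
d\phi(Y_u)=d\lambda_u(Y_u,JY_u)\ge c\,|d\phi|^2
\end{equation}
for some $c>0$. The Liouville field of $\lambda_u$ differs from $Y_u$ by a bounded
field. By the transversality of the $s_j$, the norm $|d\phi|$ tends to infinity along
$S\setminus S^\circ$. So for large $C$ the $\lambda_u$ make $\{\phi\le C\}$ into a
family of Liouville domains.

For $u=0$ the Liouville field is $Y_0$. After a $C^2$-small perturbation of $\phi$ in
the interior, which makes it a Morse function, (\ref{eq:grad}) says that this domain is
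Weinstein. For $u=1$ and large $C$ the domain contains $\{\psi\le1\}$, and has the same
completion $\widehat W$.

The completions of homotopic Liouville domains are symplectomorphic by a map which
preserves the Liouville forms outside a compact set \cite[Proposition 11.8]{CE}. Thus
$\widehat W$ has a Weinstein primitive $\lambda''$ equal to $\lambda$ outside a compact
set. Let $g^t$ be the Liouville flow of $\lambda$. For large $t$, the primitive
$\lambda'=e^{-t}(g^t)^*\lambda''$ is again Weinstein, and it equals $\lambda$ outside a
compact subset of $\{\psi<1\}$. We extend it by $\lambda$ to $S^\circ$. The set
$\{\psi\le1\}$ is a deformation retract of the connected manifold $S^\circ$. The
skeleton is the decreasing intersection of its images under the negative flow, so it
is connected.

Finally, $\nu_j\cong L_j|_{D_j}$. By Proposition \ref{prop:div} b) there is $l\notin I$
with $L_l=L_j$, and $s_l$ has no zero on $S^\circ$. This proves c). $\blacksquare$

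In the rest of the paper we write $\omega$ for $\omega'$.

\section{Singularities and stratification of the base space}\label{sec:sing}

\subsection{Blocks and charts}

By a {\it fibration} of a manifold we mean here a partition into compact connected
sets, called fibers, each of which is labelled by an integer $\ge0$, its {\it depth}.
A set is {\it saturated} if it is a union of fibers.

Let $N$ be a fibered manifold and $A$ a parameter space. We say that a map $\chi:V\to
A\times N$ {\it defines} the fibration of $V$ if it is a proper surjective submersion
with connected fibers, and the fibers of $V$ are the sets $\chi^{-1}(\{a\}\times F)$,
where $F$ is a fiber of $N$, with the same depth as $F$.

\begin{define}
A {\it block} of dimension $2d$ is a fibered manifold $N$ with a distinguished fiber
of depth $d$, called its {\it center}, of one of the following kinds.

For $d=0$, it is a point.

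For $d=1$, it is a small saturated neighborhood of a connected critical level of a
proper Morse function $h$ on a surface. The fibers are the components of the levels,
and the regular ones have depth 0.

For $d\ge2$, it is the interior of a connected Liouville domain with Weinstein
completion, whose boundary is fibered. We require that, near each fiber of the
boundary, the fibration is defined by a map onto $B^k\times N'$, where $N'$ is a block
of dimension $2d'$ with $k+d'=d-1$, and that the given fiber lies over the center of
$N'$. The center of $N$ is the skeleton. The other fibers are the images of the
boundary fibers under $g_X^t$, $t<0$, and they keep their depths.
\end{define}

Near $D_K$, the quotient by $\T^K$ is a manifold with corners. The map
$\rho_K=(\rho_j)_{j\in K}$ is a submersion on it, and the levels of this map are the
reduced symplectic manifolds. Their forms depend smoothly on the level, up to the
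corners, as one sees in Darboux coordinates.

\begin{define}
Consider a fibration of an open subset of $M$, and a fiber $L\subset D_K^\circ$. A {\it
chart} at $L$ consists of a saturated neighborhood $V$ of $L$, whose closure does not
meet the $D_j$ with $j\notin K$ and whose fibers are $\T^K$-invariant, and of a map
$$\chi=(\rho_K,x,\nu):V/\T^K\longrightarrow[0,\delta)^K\times B^k\times N,\qquad
|K|+k+d=n,$$
which defines the induced fibration. Here $N$ is a block of dimension $2d$, and $L$
lies over its center. We also require that each fiber of $V$ projects to a finite union
of isotropic submanifolds of the reduced manifold which contains it.
\end{define}

\begin{lem}\label{lem:open}
Let $V$ be the domain of a chart at $L\subset D_K^\circ$. Then each fiber $L'\subset V$
lies in some $D_{K'}^\circ$ with $K'\subset K$. It has a chart in which the functions
$\rho_j$, $j\in K\setminus K'$, are among the coordinates $x$.
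\end{lem}

{\it Proof}. Let $K'$ be the set of $j$ with $\rho_j=0$ on $L'$. Near $L'$ the map
$V/\T^{K'}\to V/\T^K$ is a principal torus bundle, and it pulls isotropic submanifolds
of reduced manifolds back to isotropic ones. Compose it with $\chi$. If $L'$ lies over
the center of $N$, this is the required chart. Otherwise, compose further with a map
which defines the fibration of $N$ near the corresponding fiber. For $d=1$ this map is
$h$. For $d\ge2$ it consists of the time of the Liouville flow and a defining map on
the boundary. $\blacksquare$

\subsection{From charts to integrable systems}

\begin{prop}\label{prop:tame}
A fibration of $M$ which has a chart at every fiber is a tame integrable system with a
global smooth moment map. The fibers of depth at most 1 contain only nondegenerate
singular points, of the types listed in Theorem \ref{thm:sing} a).
\end{prop}

{\it Proof}. Property (T1) is part of the definition of a chart. The statements below
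on strata and on basic functions are proved by induction on the dimension of the
blocks, at the same time for $M$ and for the boundaries of blocks.

{\it Stratification.} Let $O$ be the space of fibers. Its strata are the connected
components of the sets on which $K$ and the depth are constant. The base of a block of
dimension $2d>0$ is an open cone over a compact stratified manifold of dimension
$d-1$. So in a chart $O$ is the product of $B^k$ with $[0,\delta)^K$ and with such a
cone, and a product of cones is a cone. By compactness there are finitely many strata.

The coordinate vector fields of $B^k$ lift to $\T^K$-invariant vector fields on $V$
which annihilate $\rho_K$ and $\nu$. Such lifts exist locally and are glued by a
partition of unity. As $\chi$ is proper, their flows give the product structure
required in (T3).

On the strata of dimension $n$ we have $K=\emptyset$ and $d=0$. There $\pi$ is a proper
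submersion with connected Lagrangian fibers, which are therefore Liouville tori. The
union of these fibers is open, and its complement has measure zero because the center
of a block of positive dimension does. This proves (T2).

{\it Basic functions.} Call a smooth function {\it basic} if it is constant on the
fibers. Basic functions Poisson commute, since they do so on a dense set. We claim that
there is a map $\Phi:M\to\R^q$ with basic components which separates the fibers and
induces an immersion on each stratum of $O$.

We first find such a map $\Phi_N$ on a block. If $d=1$ and $h=0$ on the center, take
$h$ together with one function for each component of the complement of the center,
equal to $e^{-1/|h|}$ on that component and to zero elsewhere. If $d\ge2$, write the
points outside the skeleton as $g_X^t(y)$ with $y\in\partial N$, put $u=e^t$, and let
$$\Phi_N=e^{-1/u}\,\big(1,\Phi_{\partial N}(y)\big),$$
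extended by zero on the skeleton. The derivatives of any given order of the flow of a
smooth vector field on a compact manifold grow at most exponentially in time. So the
derivatives of $u$ and of $y$ are bounded by powers of $1/u$. Hence all derivatives of
$\Phi_N$ tend to zero along the skeleton, and $\Phi_N$ is smooth.

On the domain of a chart, the map $(\rho_K,x,\Phi_N\circ\nu)$ now has the required
properties. Composing it with bump functions on Euclidean space gives basic cut-off
functions. With their help we patch finitely many of these maps into a map $\Phi$ on
$M$. This proves the claim, and we regard $O$ as a subset of $\R^q$.

{\it Moment map.} Let $\mathcal P$ be the space of polynomial maps $P:\R^q\to\R^n$ of
degree at most $2n+1$. The 1-jets of $P$ at any $n+1$ distinct points can be prescribed
freely. Call a point of $O$ {\it bad} for $P$ if it lies on a stratum of dimension less
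than $n$, or is a critical point of $P$ on a stratum of dimension $n$. Consider the
tuples $(P,y_0,\dots,y_n)$ in which the $y_i$ are distinct bad points with the same
image. They form a countable union of manifolds of dimension at most
$$\dim{\mathcal P}+(n+1)(n-1)-n^2<\dim{\mathcal P}.$$
So for almost every $P$, each level set of $P|_O$ contains at most $n$ bad points. Its
other points are isolated in it, so it is countable and hence totally disconnected.
The components of the level sets of ${\bf F}=P\circ\Phi$ are then exactly our fibers.
By Fubini's theorem, for almost every $P$ the critical points on the top strata have
measure zero. For such a $P$, the map $\bf F$ is a moment map.

{\it Nondegeneracy.} Near a fiber of depth at most 1, the functions $\rho_K$, $x$ and
(if $d=1$) $h\circ\nu$ form a moment map. Take a point of this fiber, and perform the
local reduction by those of these functions which are regular there. The quadratic
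parts $q_i$ of the remaining functions live on a symplectic vector space whose
dimension is twice their number. Since $\chi$ is a submersion, they are nondegenerate
forms in independent pairs of linear coordinates. The differentials $dq_i$ and $dq_j$
range independently over the planes spanned by two such pairs. So the relation
$\{q_i,q_j\}=0$ forces these planes to be orthogonal for the Poisson bracket. Thus the
space splits into symplectic planes, each carrying one of the $q_i$, and the point is
nondegenerate. Only $h$ can give a hyperbolic component. $\blacksquare$

\section{The existence theorem}\label{sec:ex}

\subsection{Extension over a stratum}

Put $D^m=\bigcup_{|I|=m}D_I$, so that $D^0=M$.

\begin{prop}\label{prop:induction}
For each $m=n,n-1,\dots,0$, some open neighborhood of $D^m$ carries a fibration which
has a chart at every fiber.
\end{prop}

{\it Proof}. The set $D^n$ is finite. Near a point of $D_K$ with $|K|=n$ we take the
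fibration by the levels of $\rho_K$, all of depth 0.

Suppose that a fibration is given near $D^{m+1}$, and let $S$ be a component of $D_I$,
where $|I|=m$. Let $Q$ be the quotient by $\T^I$ of the neighborhood $\{\rho_j<\delta,\
j\in I\}$ of $S$. It is the union of the reduced manifolds $Q_a$, $a\in[0,\delta)^I$,
and $Q_0=S$. We will decrease $\delta$ several times. If $m=0$, then $Q=M$ and there is
no parameter $a$.

{\it Step 1: the collar.} Cover $S\cap D^{m+1}$ by the domains $V$ of finitely many
charts at fibers of this set. Choose $\epsilon$ in (\ref{eq:psi}) so small that
Proposition \ref{prop:wein} applies, that these domains cover the sets
$S\cap\{\rho_j\le\epsilon\}$ for $j\notin I$, and that a domain with index set $K$ does
not meet $\{\rho_j\le\epsilon\}$ for $j\notin K$.

On such a domain, $\psi$ is a function of the $\rho_j$ with $j\in K\setminus I$, and it
has no critical point where it is positive and finite. So by Lemma \ref{lem:open},
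every fiber in $S^\circ\cap\{\psi>0\}$ has a chart of the form
\begin{equation}\label{eq:chart}
(\rho_I,\psi,\chi').
\end{equation}
For small $\delta$, the sets
$$H(c,a)=Q_a\cap\{\psi=c\},\qquad 2\le c\le4,$$
are therefore compact hypersurfaces of $Q_a$, and they are unions of fibers. Each of
these fibers is a finite union of isotropic submanifolds of $Q_a$.

{\it Step 2: comparison of the reduced manifolds.} Let $W=S\cap\{\psi\le5\}$, with the
primitive $\lambda'$, the Liouville field $X$ and the skeleton $\Sk$ of Proposition
\ref{prop:wein}. Trivialize the family $Q_a$ near $W$, so that the reduced forms become
a smooth family $\omega_a$ on $W$. By the Duistermaat--Heckman theorem \cite{DH}, the
class of $\omega_a-\omega_0$ is a linear combination of the classes $c_1(\nu_j)$, $j\in
I$. These vanish on $W$ by Proposition \ref{prop:wein} c). So $\omega_a-\omega_0$ has
primitives which are smooth in $a$ and vanish for $a=0$. For small $\delta$, Moser's
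method gives symplectic embeddings
$$e_a:Q_a\cap\{\psi\le4\}\longrightarrow W,$$
which are smooth in $a$, with $e_0$ the inclusion.

The trajectories of $X$ in $W\setminus\Sk$ are parametrized by $\partial W$. For small
$\delta$, the hypersurface $e_a(H(c,a))$ is a graph
$$\{g_X^{T(c,a,y)}(y):\ y\in\partial W\},$$
where $T$ is smooth. Since $X\psi>0$, we have $\partial T/\partial c>0$ for $a=0$.

{\it Step 3: the cone.} Choose smooth functions $c,\ell,\tau$ of $s\in(-\infty,4]$,
with $c'\ge0$, $\ell'\ge0$, $c'+\ell'>0$ and $0\le\tau\le1$, such that
$$(c,\ell,\tau)=(s,0,1)\ \hbox{ for }s\ge3,\qquad
(c,\ell,\tau)=(2,s-3,0)\ \hbox{ for }s\le2.$$
Define hypersurfaces of $W$ by
$$H'(s,a)=g_X^{\ell(s)}\Big(e_{\tau(s)a}\big(H(c(s),\tau(s)a)\big)\Big).$$
This is the graph of the function $\ell(s)+T(c(s),\tau(s)a,y)$. Its derivative in $s$
equals 1 for $s\le2$, and it is positive for $a=0$. By compactness it is positive for
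all $s$ when $\delta$ is small. So for each $a$ the hypersurfaces $H'(s,a)$ foliate the
complement of $\Sk$ in the image of $e_a$, and this foliation is smooth in $a$.

Give $H'(s,a)$ the fibration transported from $H(c(s),\tau(s)a)$, with the same depths.
The maps $e_a$ are symplectic and the flow of $X$ multiplies $\omega$ by constants, so
isotropic submanifolds remain isotropic. Add $\Sk$ as one more fiber, of depth $n-m$.
Pulling back by $e_a$, we obtain a fibration of $Q\cap\{\psi\le4\}$. Pulling back once
more gives a fibration of the corresponding subset of $M$.

For $s\ge3$ this is the old fibration. For $s\le2$ the fibration of $H'(s,a)$ does not
depend on $a$, and it is the image of the fibration of $H(2,0)$ under the Liouville
flow. Thus $N=\Sk\cup\{s<2\}$ is a fixed fibered subset of $W$.

We check that there are charts at the fibers contained in $S$. The complement of the
skeleta is identified with the set of triples $(s,a,y)$ such that $y\in
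H(c(s),\tau(s)a)$. In other words, it is the pull-back of the family $H(c,a)$ by a
smooth map of parameter spaces. So an old chart (\ref{eq:chart}) gives the new chart
$(a,s,\chi'(y))$. Restricting (\ref{eq:chart}) to $H(2,0)$ shows that $N$ is a block
when $\dim S\ge4$. In that case $(a,e_a)$ is a chart at $\Sk$.

If $\dim S=2$, then $N$ is a surface and its fibers other than $\Sk$ are the circles on
which $s$ is constant. Choose a Morse function $h$ on $N$ which equals $s$ for $s\ge1$
and is less than 1 elsewhere. Replace the fibration of $N$ by the components of the
levels of $h$, with depth 1 for the critical ones and 0 for the others. These fibers
are again finite unions of isotropic submanifolds. The maps $(a,e_a)$ and $(a,h\circ
e_a)$ give charts at the critical and at the regular ones.

{\it Step 4: gluing.} Do this for all the components $S$. The compact sets
$S\cap\{\psi\le4\}$ meet neither $D^{m+1}$ nor the other components. Keep the old
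fibration on a small saturated neighborhood of the union of $D^{m+1}$ with all the sets
$S\cap\{\psi\ge7/2\}$. Use the new fibration on the sets $\{\psi<4,\
\rho_I\in[0,\delta)^I\}$. If this neighborhood and $\delta$ are small, the new pieces
are pairwise disjoint, and each meets the old piece only where $\psi>3$. There the two
fibrations agree.

We obtain a fibration near $D^m$ with a chart at each fiber in $D^m$. By Lemma
\ref{lem:open}, it has a chart at every fiber of a smaller saturated neighborhood.
$\blacksquare$

\subsection{Proof of the main theorems}

Take $m=0$ in Proposition \ref{prop:induction}, and apply Proposition \ref{prop:tame}.
This proves Theorem \ref{thm:main}.

Let $\Sigma$ be the set of fibers of depth at least 2. It is closed, because in a chart
the depth is maximal over the center. Its strata have codimension $|K|+d\ge2$. Part a)
of Theorem \ref{thm:sing} is contained in Proposition \ref{prop:tame}. A fiber over
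$\Sigma$ is the preimage of the skeleton of a block under a proper submersion, which
gives b). If $n=2$, a fiber of depth 2 is created only at the last step, where $S=M$.
This gives c). $\blacksquare$

\subsection{Proof of Theorem \ref{thm:appl}}

On a closed symplectic manifold, any smooth map to $\R^q$ with Poisson commuting
components has a level set which cannot be displaced by a Hamiltonian diffeomorphism.
This theorem is due to Entov and Polterovich \cite{EP} under some assumptions on $M$;
for the general case see Varolgunes \cite{Va}. The level sets of the map $\Phi$ in the
proof of Proposition \ref{prop:tame} are the fibers of our system. This proves a).

For b) we follow the method of \cite{Op1,Op2}. Write
$E(a)=\{\sum\pi|z_i|^2/a_i<1\}$. We prove the following statement by induction on $m$.
For each component $S$ of some $D_I$, of dimension $2m$, there are finitely many
ellipsoids of total volume $\vol S$ such that, for every $t<1$, their closures scaled
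by $t$ embed disjointly in $S^\circ$. The case $m=0$ is trivial, and the case $S=M$ is
the theorem.

Apply the induction hypothesis to the components of $S\cap D_j$, $j\notin I$. Let
$t\overline{E(a)}$ be one of the embedded ellipsoids. A neighborhood of it in $S$ is
equivariantly symplectomorphic to a neighborhood of $t\overline{E(a)}\times\{0\}$ in
$\C^{m-1}\times\C$, with polar coordinates $(\rho_j,\theta)$ on the last factor.
Consider there the primitive
$$\lambda_0=\lambda_{\rm rad}+(\rho_j-v_j)\,d\theta,$$
where $\lambda_{\rm rad}$ is the radial primitive on $\C^{m-1}$. The periods of
$\lambda_0$ and of the form $\lambda$ in (\ref{eq:lambda}) on small orbits both tend to
$-v_j$. So $\lambda-\lambda_0=dG$ for some function $G$.

Replace $\lambda$ by $\lambda-d(\chi G)$, where $\chi$ is an invariant cut-off function
equal to 1 near the ellipsoid, and do this for all the ellipsoids. The new value of
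$\lambda(R_j)$ is a convex combination of the old one and of $\rho_j-v_j$. It is
therefore still negative near $D_j$, and the Liouville flow on $S^\circ$ exists for all
negative times.

In the model, the negative flow of $\lambda_0$ starting from $tE(a)\times\{0\}$ sweeps
out the ellipsoid $E(t^2a,v_j)$. Conjugating the two flows, we extend the neighborhood
to a symplectic embedding of this ellipsoid in $S$. The images of the different
ellipsoids are disjoint, because a forward trajectory determines its end point. Each
image meets $S\setminus S^\circ$ only along $\{\rho_j=0\}$.

A disk has an area-preserving embedding in $\C\setminus\{0\}$ which increases
$\pi|z|^2$ by an arbitrarily small amount \cite{Tr,Sc}. Applying it to the last
coordinate, we embed the closures of the ellipsoids $t'E(a,v_j)$ disjointly in
$S^\circ$, for any $t'<t$. Finally, $\vol E(a,v_j)=v_j\vol E(a)/m$, and $[\omega]$ is
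Poincar\'e dual to $\sum_{j\notin I}v_jD_j$. Hence the total volume is
$$\sum_{j\notin I}\frac{v_j}m\,\vol(S\cap D_j)=\vol S.\qquad\blacksquare$$

\subsection{Two examples}

\begin{example}
Let $n=2$. Each curve $D_j$ receives a Morse function with extrema at the crossing
points. Joining the Reeb graphs of these functions at the crossing points gives a
finite graph, and $O$ is the closed cone over this graph. The crossing points are
elliptic-elliptic. The saddles of the Morse functions give walls of hyperbolic
singularities, which end on the divisor at elliptic-hyperbolic points. The fiber over
the vertex of the cone is the skeleton of the complement of the divisor.
\end{example}

\begin{example}
Let $M=\R^{2n}/\Z^{2n}$, $n\ge2$, with a constant symplectic form whose periods are
rationally independent. No hypersurface is dual to a multiple of $[\omega]$, and there
is no polarized projective variety to degenerate. Theorem \ref{thm:main} nevertheless
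gives a tame integrable system on $M$, and one of its fibers cannot be displaced.
\end{example}

\end{document}
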